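# Counterexamples to the Donaldson–Scaduto conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donaldson and Scaduto conjectured that three irreducible (−2)-classes with sum zero on a hyperkähler K3 surface $X$ determine an associative submanifold of $X\times\mathbb R^3$ with three cylindrical ends, unique up to translation. We disprove this. On a nonempty open set of hyperkähler structures there is a continuous family of embedded solutions, no two of which are translates. On a real hypersurface there is no embedded solution with the predicted topology of a three-holed 3-sphere. We also construct the predicted three-holed sphere on an open set of K3 surfaces.

## 1. Introduction

Let $X$ be the K3 manifold with a hyperkähler triple $(\omega_1,\omega_2,\omega_3)$. Give $X\times\mathbb R^3$ the $G_2$-form $\phi=dy_{123}-\sum\omega_a\wedge dy_a$. Up to scaling and rotation, which do not affect our problem, marked hyperkähler structures are parametrised by $H=\operatorname{span}[\omega_a]$. This ranges over an open subset $\mathcal P$ of the 57-dimensional Grassmannian of positive 3-planes in $H^2(X;\mathbb R)$.

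For $\alpha\in H_2(X)$ put $v(\alpha)=(\int_\alpha\omega_a)_a\in\mathbb R^3$. Fix (−2)-classes $\alpha_j$, $j\in\mathbb Z/3$, with $\sum\alpha_j=0$, and write $v_j=v(\alpha_j)$. All such triples are equivalent under diffeomorphisms of $X$.

The class $\alpha_j$ is *irreducible* if it is not a sum of two or more (−2)-classes with periods in $\mathbb R^+v_j$. Equivalently, it is represented by an embedded sphere $\Sigma_j$ that is holomorphic for the complex structure in the direction $v_j$. (Such summands are effective, and a smooth rational curve is the only effective divisor in its class.)

A *junction* is an embedded associative submanifold of $X\times\mathbb R^3$ with three ends, exponentially asymptotic to the cylinders $\Sigma_j\times\mathbb R^+v_j$. A *pair of pants* is $S^3$ minus three points.

**Conjecture** (Donaldson–Scaduto [DS, Conjecture 1]). *If the $\alpha_j$ are irreducible, then a junction exists and is unique up to translation.*

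The junction is the proposed model for a trivalent vertex of an associative submanifold in a K3-fibred $G_2$-manifold. Its topological model in [DS] is a pair of pants, and [EL, Conjecture 1] states the existence part with that topology.

**Previous results.** Esfahani and Li [EL] proved existence when $X$ is replaced by an $A_2$ ALE or ALF space. Bera, Esfahani and Li [BEL] proved uniqueness among pairs of pants in that local setting. They note that the conjecture leads one to expect no $S^1\times S^2$ summands, and that it is unresolved for K3 surfaces. Li [Li] proved a partial converse to the Donaldson–Scaduto proposal, obtaining gradient cycles as limits of associatives. I know of no earlier existence or non-existence result for junctions when $X$ is a compact K3 surface.

**Theorem A (uniqueness fails on an open set).** *There is a nonempty open subset of $\mathcal P$ on which the $\alpha_j$ are irreducible and there is a smooth one-parameter family of junctions, no two of which are translates. They are diffeomorphic to $S^1\times S^2$ minus three points.*

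So the conjecture is false, even if $H$ is assumed generic.

**Theorem B (the pair of pants need not exist).** *There is a nonempty, locally closed real hypersurface in $\mathcal P$ on which the $\alpha_j$ are irreducible and no junction has $b_1=0$. In particular, no junction is a pair of pants.*

**Theorem C (existence).** *There is a nonempty open subset of $\mathcal P$ on which the $\alpha_j$ are irreducible and some junction is a pair of pants.*

I do not decide whether a junction of some topology, possibly singular, always exists. Nor do I decide whether an embedded pair of pants is unique when it exists.

**Method.** The main tool is the idea of Joyce and Salur [JS], which extends McLean's argument to cylindrical ends. The nonlinear deformation map takes values in exact forms, and on exponentially weighted spaces these lie in the image of its linearisation. So there are no obstructions, and the number of moduli is topological. In §2 we make this uniform in degenerating families.

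In §3 we construct a pair of pants over a Kummer surface with a symmetry of order three. It meets its image under the symmetry exactly once. In §4 we pass to the quotient K3 surface, where the pair of pants has one double point, and open that point into a neck. The neck creates a first Betti number, and hence a modulus. Theorem B, proved in §5, combines a volume bound with an obstruction to Lagrangian cobordism.

## 2. Unobstructed perturbation

Let $U$ be a hyperkähler 4-manifold, not necessarily complete. Give $U\times\mathbb R^2$ the Calabi–Yau structure
$$\omega=\omega_3-dy_1\wedge dy_2,\qquad \Omega=(\omega_1+i\omega_2)\wedge(dy_1-i\,dy_2).$$
Then $\phi=-\operatorname{Re}\Omega-\omega\wedge dy_3$. Up to orientation, the associatives in $\{y_3=0\}$ are therefore the special Lagrangians, on which $\omega$ and $\operatorname{Im}\Omega$ vanish.

Identify $\mathbb R^2$ with $\mathbb C$, and for a unit vector $\tau$ put $I_\tau=\tau_1I_1+\tau_2I_2$. We call two kinds of immersion $f$ of an oriented manifold $L$ *admissible*.

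* **Surfaces.** Here $f:S^2\to U$ has $v([f])\in\mathbb R^+\tau\subset\mathbb R^2$. We use $(\omega,\Omega)=(\omega_3,\bar\tau(\omega_1+i\omega_2))$, so that special Lagrangian means $I_\tau$-holomorphic. Put $t=0$.
* **Three-folds.** Here $f:L\to U\times\mathbb R^2$, with $L$ connected and $f^*\omega$ exact. There are three ends $S^2\times(0,\infty)_t$. On them $f$ converges exponentially, with all derivatives, to product parametrisations of cylinders $\Sigma_j\times\mathbb R^+v_j$. The $\Sigma_j$ are embedded holomorphic spheres whose periods $v_j$ span $\mathbb R^2$. Extend $t$ by zero.

Fix $\gamma>0$ smaller than the rate of convergence, with $\gamma^2$ below the first positive Laplace eigenvalue of each $\Sigma_j$. Define two Banach spaces.

* $\mathcal A$ consists of the 1-forms on $L$ that are $O(e^{-\gamma t})$ in $C^{1,1/2}$.
* $\mathcal C$ consists of the pairs $(\beta,\mu)$ that are $O(e^{-\gamma t})$ in $C^{0,1/2}$, where $\beta$ is an exact 2-form and $\mu$ is a top-degree form with $\int\mu=0$.

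Let $J$ be the ambient complex structure. For small $\nu\in\mathcal A$ set
$$f_\nu=\exp_f(Jf_*\nu^\sharp),\qquad F(\nu)=(f_\nu^*\omega,\ f_\nu^*\operatorname{Im}\Omega),\qquad D\nu=(-d\nu,\ d{*\nu}).$$

**Lemma 1.** *$F$ takes values in $\mathcal C$. The operator $D:\mathcal A\to\mathcal C$ is surjective, with kernel of dimension $b_1(L)$.*

*Proof.* For surfaces this is Hodge theory. For three-folds we adapt [JS, §§3–4].

The form $f_\nu^*\omega$ is exact because $f_\nu$ is homotopic to $f$. We have $\operatorname{Im}\Omega=d(y_1\omega_2-y_2\omega_1)$, and this primitive vanishes on $\Sigma_j\times\{y\}$ for $y\in\mathbb Rv_j$. Stokes' theorem gives $\int f_\nu^*\operatorname{Im}\Omega=0$.

By Lockhart–McOwen theory [LM] (see [Ma] for Hölder spaces), $d+d^*$ is Fredholm on forms of order $e^{-\gamma t}$. Its image is the annihilator of its kernel on forms of order $e^{\gamma t}$. By the choice of $\gamma$, an element of that kernel converges exponentially on each end to a translation-invariant closed and coclosed form. So each homogeneous component $\chi$ is bounded and harmonic, with $d\chi$ and $d^*\chi$ decaying. Integration by parts gives $d\chi=d^*\chi=0$.

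Let $(\beta,\mu)\in\mathcal C$. Integrating from $t=\infty$ gives primitives of $\beta$ of order $e^{-\gamma t}$ on the ends. Since $\beta$ is exact and $H^1(S^2)=0$, they extend to a global primitive. Hence $\beta$ is orthogonal to the bounded coclosed 2-forms. Also $*\mu$ is orthogonal to the constants.

We can therefore solve $(d+d^*)(\nu+\eta)=-\beta-*\mu$ with decaying forms $\nu,\eta$ of degrees 1 and 3. The form $d^*\eta$ is closed, so it vanishes by integration by parts. Thus $D\nu=(\beta,\mu)$.

Finally, $\ker D$ is the space of $L^2$ harmonic 1-forms. This is isomorphic to the image of $H^1_c(L)\to H^1(L)$ [APS, Proposition 4.9]. The image is all of $H^1(L)$ because $H^1(S^2)=0$. ∎

Now consider a family of admissible immersions with a common $\gamma$, each equipped with a function $\rho:L\to(0,1]$ such that $\rho_*=\inf\rho>0$. Call the family *controlled* if the following hold uniformly on the balls $B_x\subset L$ of radius $c\rho(x)$, for some fixed $c>0$:

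* $\rho$ is comparable to $\rho(x)$;
* after rescaling by $\rho(x)^{-1}$, the immersion and the ambient structure have bounded geometry to all orders.

Write $|\sigma|_k=\sum_{i\le k}\rho^i\sup|\nabla^i\sigma|+\rho^{k+1/2}[\nabla^k\sigma]_{1/2}$, computed on $B_x$. Pointwise $O(\cdot)$ estimates below are meant in every $|\cdot|_k$. We use the norms
$$\|\nu\|_{\mathcal A}=\sup\rho^{1/2}e^{\gamma t}|\nu|_1,\qquad \|\sigma\|_{\mathcal C}=\sup\rho^{3/2}e^{\gamma t}|\sigma|_0 .$$

**Proposition 2.** *Suppose a controlled sequence satisfies:*

1. *$\|\nu\|_{\mathcal A}\le C\|D\nu\|_{\mathcal C}$ on a closed subspace $\mathcal B\subset\mathcal A$ of codimension $b_1(L)$, with $C$ uniform;*
2. *$\rho_*^{-3/2}\|F(0)\|_{\mathcal C}\to0$.*

*Then eventually there is a smooth $\nu$ with $F(\nu)=0$ and $\|\nu\|_{\mathcal A}\le C'\|F(0)\|_{\mathcal C}$. In particular $|\nu|_1/\rho\to0$ uniformly.*

*Proof.* By Lemma 1 and (1), $D:\mathcal B\to\mathcal C$ is an isomorphism with uniformly bounded inverse. Cartan's formula gives
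$$dF_0(\nu)=(-d\nu,\ d(\psi\,{*\nu})),\qquad \psi=*f^*\operatorname{Re}\Omega .$$
By (2) the tangent planes become special Lagrangian, so $\psi\to1$ uniformly when $L$ is suitably oriented. By interpolation, $|\psi-1|_1\to0$ uniformly. Hence $dF_0:\mathcal B\to\mathcal C$ is also uniformly invertible.

Put $Q=F-F(0)-dF_0$. It takes values in $\mathcal C$ by Lemma 1. On a rescaled ball, $F$ is a uniformly smooth function of $(\nu/\rho,\nabla\nu)$. So for $\|\nu\|,\|\nu'\|\ll\rho_*^{3/2}$,
$$\|Q(\nu)-Q(\nu')\|_{\mathcal C}\le C\rho_*^{-3/2}(\|\nu\|+\|\nu'\|)\|\nu-\nu'\|.$$
By (2), the map $\nu\mapsto-dF_0^{-1}(F(0)+Q(\nu))$ is a contraction of the ball of radius $C'\|F(0)\|$ in $\mathcal B$.

The equation $F(\nu)=0$ is overdetermined elliptic. The fixed point is therefore smooth, with $|\nu|_{k+1}\le C_k(|\nu|_1+\rho|F(0)|_k)$ on smaller balls. ∎

**Checking hypothesis (1).** Suppose it fails, and take $\nu_n\in\mathcal B$ with $\|\nu_n\|=1$ and $\|D\nu_n\|\to0$. By the Schauder estimates there are points $x_n$ at which $\rho^{1/2}e^{\gamma t}|\nu_n|\ge c>0$. Rescale by $\rho(x_n)^{-1}$ about $x_n$ and normalise. A subsequence converges to a *nonzero closed and coclosed 1-form on the pointed limit, bounded by the limit of the normalised weight* $\rho^{-1/2}e^{-\gamma t}$. It suffices to exclude such forms.

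A singularity of order $r^{-1/2}$ along a submanifold of codimension at least two is removable. Indeed, a cutoff at distance $r$ produces an error of order at most $r^{1/2}$ in $L^1_{\rm loc}$.

**Corollary 3.** *Let $f$ be an admissible special Lagrangian three-fold.*

*(a) The nearby special Lagrangians with the same asymptotic cylinders form a manifold of dimension $b_1(L)$.*

*(b) Suppose $f_*H_2(L;\mathbb R)$ is spanned by the $[\Sigma_j]$. Then $f$ deforms to an admissible special Lagrangian for every hyperkähler triple on $U$ that is sufficiently close in $C^\infty_{\rm loc}$, after a small rotation of that triple. Embeddedness is preserved. So is the property that the only self-intersection is one transverse double point.*

*Proof.* Part (a) follows from Lemma 1 and the implicit function theorem. It is the special Lagrangian version of [JS]; compare [ST].

For (b), rotate the new triple so that the new periods $v_j'$ lie in $\mathbb R^2$. Proposition 2 for surfaces, with $\rho=1$, gives nearby holomorphic spheres $\Sigma_j'$. Since $\sum v_j=\sum v_j'=0$, a linear map $A$ close to the identity takes each $v_j$ to $v_j'$.

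Compose $f$ with $A$. On the $j$th end also compose with a small diffeomorphism of $U$ carrying $\Sigma_j$ to $\Sigma_j'$, cut off in $0<t<1$. The result is admissible by the hypothesis on $H_2$. As the new triple approaches the old one, its error tends to zero in $\mathcal C$ and its operator $D$ converges in norm. Apply Proposition 2 with $\rho=1$ and with $\mathcal B$ a fixed complement of the original kernel.

The last assertions hold because the solution is uniformly $C^1$-close to $A\circ f$, whose ends approach three diverging embedded cylinders. ∎

## 3. A pair of pants over a Kummer surface

### 3.1 The flat model

Let $\lambda=e^{2\pi i/3}$ and $m_j=\lambda^j\in\mathbb R^2$. Put
$$E=\mathbb C/\{u:\langle m_j-m_k,u\rangle\in2\pi\mathbb Z\text{ for all }j,k\}.$$
The functions $\theta_j=e^{-i\langle m_j,u\rangle}$ identify $E$ with $U(1)^3/U(1)$. Multiplication by $\lambda$ permutes them cyclically. Its fixed points are $0$ and $\pm o$, where $o=[1:\lambda:\lambda^2]$.

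The nonzero 2-torsion points are the points $b_j$ at which $\theta_j=-1$ and the other two coordinates are 1. The circle $\Gamma_j=\{\theta_{j+1}=-\theta_{j+2}\}$ is parallel to $m_j$, contains $b_{j+1}$ and $b_{j+2}$, and avoids $0,\pm o$. We have
$$\lambda b_j=b_{j+1},\qquad\lambda\Gamma_j=\Gamma_{j+1},\qquad\Gamma_j\cap\Gamma_{j+1}=\{b_{j+2}\}.$$

Give $T=E\times E$, with coordinates $(z,u)$, its flat Kähler form $\omega_3$ and the form $\omega_1+i\omega_2=dz\wedge du$. The triple is preserved by $-1$ and by
$$g(z,u)=(\lambda^{-1}z,\lambda u).$$
Both act trivially on the factor $\mathbb R^2$ of $T\times\mathbb R^2$. Define
$$P=\Big\{(u,y)\in E\times\mathbb R^2:\sum_je^{-\langle m_j,y\rangle}\theta_j(u)=0\Big\},\qquad\tilde L=\Gamma_0\times P .$$

In the coordinates $W_a=y_a+iu_a$, $a=1,2$, the surface $P$ is a complex line in $(\mathbb C^*)^3/\mathbb C^*$, so it is a three-punctured sphere. The equation $dW_1\wedge dW_2=0$ on $P$ reads
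$$du_1\wedge du_2=dy_1\wedge dy_2,\qquad du_2\wedge dy_1=du_1\wedge dy_2 .$$
Since $dz$ is real on $\Gamma_0$, this says that $\tilde L$ is special Lagrangian. Flat models of this type are also used in [CLL].

The ends of $\tilde L$ converge at rate $e^{-3t/2}$ to $T_j\times\mathbb R^+m_j$, where $T_j=\Gamma_0\times\Gamma_j$. The involution $-1$ preserves $\tilde L$. Its fixed set there consists of six arcs
$$\{(b_i,b_k)\}\times c_k\quad(i=1,2;\ k\in\mathbb Z/3),\qquad c_k=\Big\{y:e^{-\langle m_k,y\rangle}=\sum_{l\ne k}e^{-\langle m_l,y\rangle}\Big\}.$$
The curve $c_k$ joins the ends $k+1$ and $k+2$.

**Lemma 4.**

*(a) $\tilde L/\pm$ is homeomorphic to a pair of pants.*

*(b) $\tilde L\cap g\tilde L=\{(b_1,\pm o,0)\}$, and this intersection is transverse.*

*(c) $T_j\cap gT_j$ is the single transverse point $(b_1,b_{j+2})=g(b_2,b_{j+1})$.*

*Proof.* (a) Fill in the punctures of $P$. The involution then acts on $S^1\times S^2$ by a reflection in each factor. The quotient is $[0,1]\times S^2$ with both boundary spheres folded onto discs, which is $S^3$. The punctures lie on the equator, so they remove three disjoint tame arcs.

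(b) We have $g\tilde L=\Gamma_2\times\lambda P$, where $\lambda$ acts on $u$ only, and $\Gamma_0\cap\Gamma_2=\{b_1\}$. A triangle is determined by its side lengths up to rotation and reflection. So on $P$ the value of $y$ determines $u$ up to sign.

A point of $P\cap\lambda P$ therefore satisfies $\lambda u=\pm u$. As $\lambda$ has order three, this forces $\lambda u=u$. No point of $P$ has $u=0$, and $u=\pm o$ forces $y=0$. At each of these two points, the tangent planes of $P$ and $\lambda P$ are $du=\kappa\,dy$ and $du=\lambda\kappa\,dy$, for some $\kappa\in\{i,-i\}$. They are transverse.

(c) This follows from $gT_j=\Gamma_2\times\Gamma_{j+1}$. ∎

**Orientation of the arcs.** Direct the arc over $(b_1,b_k)$ towards end $k+1$, and the arc over $(b_2,b_k)$ towards end $k+2$. Then:

$(*)$ Along end $j$, two arcs are outgoing and two are incoming. The outgoing arcs lie over $(b_1,b_{j+2})$ and $(b_2,b_{j+1})$.

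### 3.2 The metric and the caps

The Eguchi–Hanson space $M_\delta$ is the minimal resolution of $\mathbb C^2/\pm$, with
$$\omega_1+i\omega_2=dz\wedge du,\qquad\omega_3=\tfrac i2\partial\bar\partial G(r^2),\qquad G'(s)=\sqrt{1+\delta^4/s^2}.$$

Let $K$ be the Kummer resolution of $T/\pm$. Fix a small $r_0$. Use $M_\delta$ on $\{r\le r_0\}$ at all sixteen points, and cut off its potential to the flat one on $r_0\le r\le2r_0$. This gives a $g$-invariant Kähler form $\tilde\omega$. Put $\rho=(r^4+\delta^4)^{1/4}$ for $r\le r_0$, and extend it by a constant.

Let $K_\delta$ be $K$ with the Ricci-flat form $\omega_3$ in a multiple of $[\tilde\omega]$, normalised by $\omega_3^2=\omega_1^2$. It is $g$-invariant by uniqueness, and
$$\omega_3-\tilde\omega=O(\delta^4\rho^{-3}).\tag{3.1}$$

This is the usual Kummer gluing (compare [D]); we recall the argument. The volume form of $\tilde\omega$ has error $O(\delta^4)$. On functions of mean zero, the Laplacian from Hölder weight $\rho^{-1}$ to weight $\rho^{-3}$ is uniformly invertible. Otherwise, blowing up would give a nonzero harmonic function of order $\rho^{-1}$ on $M_1$, on the punctured cone, or with mean zero on $T/\pm$, and none exists. The quadratic term of the Monge–Ampère equation has norm $O(\delta^{-3})$. Contraction then gives a potential of order $\delta^4\rho^{-1}$, which proves (3.1).

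For a unit vector $\tau$, define a diffeomorphism of $\mathbb C^2\setminus0$ by
$$\Phi_\tau(x)=(\cos\vartheta+\sin\vartheta\,I_3I_\tau)x,\qquad\tan2\vartheta=\delta^2/|x|^2,\quad0<\vartheta<\pi/4,$$
using the flat complex structures. It preserves $|x|$ and commutes with $SU(2)$. For an $I_\tau$-complex line $\Pi$, let $\ell(\tau,\Pi)$ be the closure of $\Phi_\tau(\Pi\setminus0)/\pm$ in $M_\delta$.

**Lemma 5.** *The surface $\ell(\tau,\Pi)$ is a smoothly embedded plane, holomorphic for the complex structure $I_\tau$ of $M_\delta$. It meets the exceptional curve once, transversely, with a sign independent of $(\tau,\Pi)$. If $\Pi\ne\Pi'$, then $\ell(\tau,\Pi)\cap\ell(\tau,\Pi')=\emptyset$.*

*Proof.* The construction is equivariant under $U(2)$, which acts transitively on pairs $(\tau,\Pi)$. So take $\tau=1$ and $\Pi=\mathbb R^2$, with coordinate $\xi=\xi_1+i\xi_2$. In the coordinates $p=z+iu$ and $q=z-iu$, the surface is
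$$p=(\cos\vartheta-\sin\vartheta)\,\xi,\qquad q=(\cos\vartheta+\sin\vartheta)\,\bar\xi .$$

It is invariant under the circle action $(e^{i\varphi}p,e^{-i\varphi}q)$. Up to constant factors, the moment maps of this action for $\omega_2$ and $\omega_3$ are $\operatorname{Im}(pq)$ and $G'(r^2)(|q|^2-|p|^2)$. On the surface they equal $0$ and $2\delta^2$. Hence $\omega_2$ and $\omega_3$ vanish on it.

Put $\zeta=\xi^2$. In the standard chart of the resolution,
$$(q^2,\ p/q)=\Big(\big(1+\delta^2(|\zeta|^2+\delta^4)^{-1/2}\big)\bar\zeta,\ \ \frac{\zeta}{\delta^2+(|\zeta|^2+\delta^4)^{1/2}}\Big).$$
This is a smooth embedding, transverse to the exceptional curve $q^2=0$.

Disjointness away from the exceptional curve follows from the injectivity of $\Phi_\tau$. On the exceptional curve, note that $\Pi$ and the point $p/q=0$ have the same stabiliser in $SU(2)$, namely the circle above. So distinct lines give distinct points. ∎

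The metric of $\ell$ is rotationally symmetric and asymptotic to a cone of angle $\pi$. It is uniformly equivalent to $|d\zeta|^2/(|\zeta|+\delta^2)$. The map $\zeta\mapsto\zeta(|\zeta|+\delta^2)^{-1/2}$ is therefore uniformly bi-Lipschitz from $\ell$ to the Euclidean plane.

### 3.3 The approximate solution

Parametrise one of the six oriented arcs by arclength as $c(s)$, and put $\tau=c'(s)$. The function $c$ extends holomorphically to a strip of uniform width. Centre the coordinates $(z,u)$ at $(b_i,b_k)$. Then the equations $z=\xi_1$ and $W=c(s+i\xi_2)$ parametrise $\tilde L$ near the arc as
$$(x,c(s))+\mathcal R(s,\xi),\qquad x=(\xi_1,\xi_2\tau),\qquad\mathcal R=O(|\xi|^2).$$
Here $x$ ranges over the $I_\tau$-complex line $\Pi_\tau=\operatorname{diag}(1,\tau)\mathbb R^2$.

Put $r=|\xi|$ and replace this map by
$$f(s,\xi)=\big(x+\chi_0(r)(\Phi_\tau(x)-x),\ c(s)\big)+\chi_1(r/\delta)\,\mathcal R(s,\xi).$$
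The cutoff $\chi_0$ is 1 for $r\le r_0/2$ and 0 for $r\ge r_0$. The cutoff $\chi_1$ is 0 on $[0,1]$ and 1 on $[2,\infty)$.

By Lemma 5 and $U(2)$-equivariance, $f$ is smooth in $(s,\zeta)$. Doing this at all six arcs gives an immersion $f:L\to K_\delta\times\mathbb R^2$ of a pair of pants, controlled at scale $\rho$.

Its ends converge to $\Sigma_j^{\rm app}\times\mathbb R^+m_j$. The sphere $\Sigma_j^{\rm app}$ is $T_j/\pm$ with its four cone points replaced by caps. By $(*)$, two of the caps are $\ell(m_j,\Pi_{m_j})$. The other two are $\ell(-m_j,\Pi_{m_j})$, with reversed orientation.

The four intersection numbers with exceptional curves therefore sum to zero. These curves have equal areas, and the flat $\omega_3$ vanishes on $T_j$. It follows that
$$v([\Sigma_j^{\rm app}])=\tfrac12\operatorname{area}(T_j)\,m_j\in\mathbb R^2 .$$
Thus $\Sigma_j^{\rm app}$ is admissible. The ends generate $H_2(L)$, so $f^*\omega$ is exact.

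**Lemma 6.** *On $L$ and on $\Sigma_j^{\rm app}$ we have $F(0)=O(\delta^2/\rho)$.*

*Proof.* By (3.1) we may compute with $\tilde\omega$. Where $r\ge r_0/2$, all data differ by $O(\delta^2)$ from the flat solution. Where $r\le2\delta$, the immersion rescaled by $\delta^{-1}$ differs by $O(\delta)$ from the special Lagrangian $\ell(\tau,\Pi_\tau)\times\mathbb R\tau$.

Near a point with $r=a\in[2\delta,r_0/2]$, rescale by $a^{-1}$. The rescaled immersion and ambient forms are uniformly smooth functions of the two independent parameters $a\in[0,r_0/2]$ and $b=\delta^2/a^2\in[0,1/4]$. At $a=0$ we obtain $\ell(\tau,\Pi_\tau)\times\mathbb R\tau$. At $b=0$ we obtain a rescaling of $\tilde L$. The error vanishes in both cases, so it is $O(ab)=O(\delta^2/r)$.

Letting $t\to\infty$ gives the estimate on $\Sigma_j^{\rm app}$. ∎

### 3.4 The linear estimate

The spheres $\Sigma_j^{\rm app}$ are uniformly bi-Lipschitz to a fixed sphere, so their first eigenvalues have a positive lower bound. Fix $0<\gamma<1/4$ such that $\gamma^2$ is less than half this bound and less than the first eigenvalue of $T_j$.

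As $\delta\to0$, the pointed limits of $f$, rescaled by $\rho^{-1}$, are the following, up to scale:
$$\text{(a) }\tilde L/\pm,\qquad\text{(b) }(T_j/\pm)\times\mathbb Rm_j,\qquad\text{(c) }(\Pi_\tau/\pm)\times\mathbb R\tau,\qquad\text{(d) }\ell(\tau,\Pi_\tau)\times\mathbb R\tau .$$
Cases (a) and (b) occur when $\rho$ stays bounded below, case (c) when $\delta\ll\rho\ll1$, and case (d) when $\rho/\delta$ is bounded. Convergence is smooth, with multiplicity one, away from the singular sets. Replacing $f$ by $f_\nu$ with $|\nu|_1=o(\rho)$ does not change these limits.

**Lemma 7.** *Hypothesis (1) of Proposition 2 holds with $\mathcal B=\mathcal A$, both for $\Sigma_j^{\rm app}$ and for any controlled admissible perturbation of $f$ with these limits.*

*Proof.* Let $\nu$ be a limiting closed and coclosed form. In cases (a)–(c), lift it to the double cover and remove its singularities.

(a) The form decays exponentially on $\Gamma_0\times P$. Since $P$ has genus zero, $H_1$ is generated by loops in the ends, so all periods of $\nu$ vanish. Thus $\nu=dh$ with $h$ bounded and harmonic. Integration by parts gives $\nu=0$.

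(b) The components of $\nu$ are harmonic functions on $T_j\times\mathbb R$, bounded by $Ce^{-\gamma t}$ for all real $t$. They vanish by Fourier expansion.

(c) The components are bounded harmonic functions on $\mathbb R^3$ that tend to zero far from the axis. They vanish.

(d) The function $\nu(\partial_s)$ is harmonic and $O(\rho^{-1/2})$, uniformly in $s$. After translating in $s$ and passing to a limit, its absolute value attains the original supremum. So it vanishes by the maximum principle. Since $\nu$ is closed, it is then pulled back from $\ell$. There $\nu=dh$ with $h$ harmonic and $O(r^{1/2})$. The nonconstant harmonic Fourier modes on $\ell$ grow like $r^{2n}$ with $n\ge1$, so $\nu=0$.

For $\Sigma_j^{\rm app}$, the limits are the cross-sections of (b)–(d). The last two are covered above. For the first, $T_j$ has no nonzero harmonic 1-form invariant under $-1$. ∎

### 3.5 The exact solution

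**Proposition 8.** *For small $\delta$ there is an embedded admissible special Lagrangian pair of pants $L_\delta\subset K_\delta\times\mathbb R^2$ such that:*

1. *$\Sigma_j\cap g\Sigma_j=\emptyset$ for each $j$;*
2. *$L_\delta\cap gL_\delta$ is one transverse point;*
3. *the closure of the projection of $L_\delta$ to $K_\delta$ contains no fixed point of $g$.*

*Proof.* We have $\rho_*=\delta$. On $\Sigma_j^{\rm app}$, Lemma 6 gives $\|F(0)\|_{\mathcal C}=O(\delta^2)$. Proposition 2 and Lemma 7 give holomorphic spheres $\Sigma_j$, defined by 1-forms $\nu_j=O(\delta^2\rho^{-1/2})$.

Deform $f$ on its $j$th end by $\nu_j$, cut off in $0<t<1$. The resulting immersion is asymptotic to $\Sigma_j\times\mathbb R^+m_j$, and its error is $O(\delta^2\rho^{-3/2})$.

All ingredients of its construction converge to their cylindrical limits at rate at least $e^{-t}$. After rescaling by $\rho^{-1}$, it therefore differs from the exact cylinder by $O(e^{-t}/\rho)$. Its error satisfies this bound too. Combining the two bounds,
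$$\rho^{3/2}|F(0)|_k\le C_k\min(\delta^2,e^{-t})\le C_k\,\delta^{2-2\gamma}e^{-\gamma t}.$$
Since $2-2\gamma>3/2$, Proposition 2 gives a special Lagrangian $L_\delta$.

*Embeddedness.* Suppose two distinct points have the same image, along a sequence $\delta\to0$. Rescale about that image. The limits (a)–(d) are embedded with multiplicity one, so the two points lie at intrinsic distance $o(\rho)$. This contradicts control at scale $\rho$. The same argument applies to the $\Sigma_j$.

*Properties (1) and (2).* Take points of $L_\delta\cap gL_\delta$ along a sequence $\delta\to0$. If $y$ stays bounded, they converge to $(\tilde L\cap g\tilde L)/\pm$. By Lemma 4(b), this is one transverse point, away from the singular set. Near it there is exactly one intersection, and it is transverse.

Otherwise $y\to\infty$ along some end $j$, after passing to a subsequence. By Lemma 4(c), the $K$-components converge to $(b_1,b_{j+2})$ in $T/\pm$. The two sheets come from the arcs over $(b_1,b_{j+2})$ and $(b_2,b_{j+1})$. Both arcs are outgoing by $(*)$, so $\tau\to m_j$ on both.

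Put $\Pi=\Pi_{m_j}$ and rescale $K_\delta$ by $\rho^{-1}$. We obtain either a nonzero point of $\Pi\cap g\Pi$, or a point of $\ell(m_j,\Pi)\cap\ell(m_j,g\Pi)$. Lemmas 4(c) and 5 exclude both. This proves (2), and the same rescaling argument proves (1).

*Property (3).* A fixed point of $g$ lies over a point with $\lambda z=\pm z$, so $z\in\{0,\pm o\}$. On $L_\delta$ the coordinate $z$ is uniformly close to $\Gamma_0$, which avoids these points. ∎

Applying Corollary 3(b) to $L_\delta$ proves **Theorem C**.

## 4. Proof of Theorem A

### 4.1 A pair of pants with a double point

Fix a small $\delta$, and let $U$ be the regular part of the hyperkähler orbifold $K_\delta/\langle g\rangle$. By Proposition 8, $L_\delta$ descends to an admissible special Lagrangian immersion in $U\times\mathbb R^2$. Its asymptotic spheres are embedded, and its only self-intersection is one transverse double point.

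The minimal resolution $X$ of $K_\delta/\langle g\rangle$ is a K3 surface. As a Kähler class on $X$ tends to the pullback of the orbifold class, its Ricci-flat metric converges to the orbifold metric in $C^\infty_{\rm loc}(U)$ [KT, CT].

Corollary 3(b) now gives a hyperkähler structure $H_*$ on $X$ and an admissible special Lagrangian pair of pants $f:L\to X\times\mathbb R^2$ with exactly one double point, which is transverse. Its asymptotic spheres are embedded holomorphic spheres. Their classes $\alpha_j$ are therefore irreducible (−2)-classes, and they sum to zero.

### 4.2 Opening the double point

For compact special Lagrangians, this step is due to Butscher, Lee and Joyce [Bu, Le, J]. We prove the version needed here.

Any two transverse special Lagrangian planes in $\mathbb C^3$ are the asymptotic planes of a Lawlor neck $N\cong S^2\times\mathbb R$ ([La]; see [J, §9]). This is an embedded special Lagrangian whose ends are graphs of size $O(r^{-2})$ over the planes.

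Take normal coordinates at the double point. The two sheets of $f$ are graphs of size $O(r^2)$ over their tangent planes. Put $R=\epsilon^{3/4}$. Replace the two sheets by $\epsilon N$ inside radius $R$, and interpolate between the graphs on $R\le r\le2R$. Both graphs have size $O(R^2)$ there, since $\epsilon^3R^{-2}=R^2$.

This gives an embedding of $L'=L\#(S^1\times S^2)$. The group $H_2(L')$ is generated by the ends and by a cross-section $S$ of the neck, which lies in a coordinate ball. So the image of $H_2(L')$ is spanned by the $\alpha_j$, and the embedding is admissible.

The family is controlled at a scale $\rho$ comparable to $\max(\epsilon,r)$ near the neck and to 1 elsewhere. The error is $O(\rho)$ and is supported in $r\le2R$. Hence, for a fixed small $\gamma$,
$$\|F(0)\|_{\mathcal C}=O(R^{5/2})=O(\epsilon^{15/8})=o(\rho_*^{3/2}).$$

Take $\mathcal B=\{\nu:\int_S*\nu=0\}$, which has codimension $1=b_1(L')$. To verify hypothesis (1), we exclude a nonzero limiting form $\nu$ in four cases.

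* *On $L$ minus two points.* The singularities are removable, and $\nu=0$ by Lemma 1 because $b_1(L)=0$.
* *On $\Sigma_j\times\mathbb R$.* Here $|\nu|\le Ce^{-\gamma t}$ for all $t$. Separation of variables and the choice of $\gamma$ give $\nu=0$.
* *On $\mathbb R^3\setminus0$.* The singularity is removable and $\nu$ decays, so $\nu=0$.
* *On $N$.* Here $\nu=dh$ with $h$ harmonic and $O(r^{1/2})$, and $\int_S*dh=0$. On the two asymptotically Euclidean ends, $h=c_\pm+O(r^{-1})$ and $dh=O(r^{-2})$. Thus $\int_N|dh|^2=(c_+-c_-)\int_S*dh=0$.

For small $\epsilon$, Proposition 2 gives a special Lagrangian. It is embedded, because the correction is $o(\rho)$ and the approximate solution has a tubular neighbourhood of radius comparable to $\rho$. So $H_*$ admits a junction diffeomorphic to $L'$.

### 4.3 Conclusion

The image of $H_2(L')$ is spanned by the $\alpha_j$, and hyperkähler triples can locally be chosen to depend smoothly on $H$. By Corollary 3(b), such a junction exists for every $H$ near $H_*$. The spheres $\Sigma_j$ remain embedded, so the $\alpha_j$ remain irreducible.

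By Corollary 3(a), each of these junctions lies in a one-dimensional family of distinct junctions with the same asymptotic cylinders. A translation carrying one member to another preserves each of the lines $\mathbb Rv_j$, so it is zero. ∎

## 5. Proof of Theorem B

Choose a triangle $p_0p_1p_2$ in $\mathbb R^2\times0\subset\mathbb R^3$ and a point $q$ in its interior. Let $Y$ be the Gibbons–Hawking $A_3$ ALE space with these four centres.

A segment joining two centres lifts to a holomorphic sphere whose period is proportional to the segment. All the segments are horizontal, so $\omega_3$ is exact and these spheres are $\omega_3$-Lagrangian. Let $\alpha_j$ be the class over the cyclically oriented edge opposite $p_j$. Write $Y_R$ for the region of radius at most $R$.

**Proposition 9.** *Let $R$ be large. Suppose a hyperkähler K3 surface $X$ contains a copy of $Y_{2R}$ on which $\omega_3$ is exact and the triple is sufficiently $C^\infty$-close to that of $Y$. Then the $\alpha_j$ are irreducible, and no junction has $b_1=0$.*

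*Proof.* The three edge spheres persist as holomorphic spheres by Proposition 2, so the $\alpha_j$ are irreducible. Suppose $L$ is a junction with $b_1(L)=0$. We use only $C^1$ convergence on its ends.

*Step 1: $L$ is a connected special Lagrangian.* There is no compact component, because $\phi$ is exact. The ends of each component sum to zero in homology, so $L$ is connected. The function $y_3$ is harmonic on $L$ and tends to zero at infinity, so it vanishes, as in [BEL].

*Step 2: $L\subset Y_R\times\mathbb R^2$.* The contraction of $\operatorname{Re}\Omega$ with a normal vector vanishes on $L$. Contracting with $\partial_{y_a}$ therefore gives $\omega_a|_L=*dy_a$ for $a=1,2$. Hence
$$dy_a\wedge\omega_a=|dy_a|^2\operatorname{vol},\qquad|dy_1|^2+|dy_2|^2=1 .$$
Fix $y^0\in\mathbb R^2$, and let $\chi_a$ be the truncation of $y_a-y_a^0$ to $[-R,R]$. Apply Stokes' theorem to $\chi_1\omega_1+\chi_2\omega_2$. Since $\Sigma_j$ has area $|v_j|$, we obtain
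$$\operatorname{vol}\big(L\cap\{|y-y^0|\le R\}\big)\le2R\sum_j|v_j| .$$
A related linear volume bound appears in [Li].

If $L$ left $Y_R\times\mathbb R^2$, then by connectedness it would contain a point at radius $R$. The ambient ball of radius $R/4$ about that point is almost Euclidean. The monotonicity formula would give $L$ volume at least $cR^3$ in that ball, with $c$ independent of $R$. For large $R$ this is a contradiction.

*Step 3: a test sphere.* Add a fifth centre $q'$, far out on the ray from $q$ through the midpoint of $p_1p_2$. Let $Y'$ be the resulting ALE space. Its form $\omega_3$ is again exact, and $Y'$ converges to $Y$ on compact sets as $q'\to\infty$.

The forms $\omega_3$ of $X$ and $Y'$ are thus exact and close on $Y_{2R}$. Moser's argument embeds a neighbourhood of $Y_R\subset X$ symplectically in $Y'$, by a map close to the inclusion. The image of $\Sigma_j$ is $C^1$-close to the corresponding edge sphere $\Sigma_j'$. It is therefore Hamiltonian isotopic to $\Sigma_j'$, since $H^1(S^2)=0$.

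Let $\Theta\subset Y'$ be the Lagrangian sphere over $qq'$. It is disjoint from $\Sigma_1'$ and $\Sigma_2'$, and meets $\Sigma_0'$ cleanly in one circle. For closed exact Lagrangians with connected clean intersection, Floer homology in characteristic two is the homology of the intersection ([Po]; see [KS] for these spheres). Thus
$$HF(\Theta,\Sigma_1)=HF(\Theta,\Sigma_2)=0,\qquad\operatorname{rank}HF(\Theta,\Sigma_0)=2.\tag{5.1}$$

*Step 4: the obstruction.* By Step 2 we may regard $L$ as an embedded Lagrangian in $Y'\times\mathbb R^2$. In a Weinstein neighbourhood of each asymptotic cylinder, $L$ is the graph of a small closed, hence exact, 1-form. Cut off a primitive far along each end, and then bend the three rays in the plane. This gives an embedded Lagrangian cobordism from $\Sigma_0$ to the pair $\Sigma_1,\Sigma_2$, in some order, with $b_1=0$.

The manifold $Y'$ is simply connected, exact and tame, with $c_1=0$. So the cobordism and all the spheres are exact, with zero Maslov class.

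For such a cobordism, Biran and Cornea [BC, Theorem 2.2.1] show that $CF(\Theta,\Sigma_0)$ is quasi-isomorphic to the cone of a chain map between $CF(\Theta,\Sigma_1)$ and $CF(\Theta,\Sigma_2)$. This contradicts (5.1). ∎

**Existence of such K3 surfaces.** We use the principle that ALE bubbles are determined by the rescaled periods (compare [Ta]). Here is the argument in our case.

Embed the lattice $A_3=H_2(Y)$ primitively in $H_2(X)$. Let $\zeta_a\in A_3\otimes\mathbb R$ represent the periods of $Y$, so that $\zeta_3=0$. Choose orthonormal positive classes $h_1,h_2,h_3\perp A_3$ such that the only (−2)-classes orthogonal to all three are the roots of $A_3$. Put $H_n=\operatorname{span}(h_a+\zeta_a/n)$.

Any (−2)-classes whose $H_n$-periods tend to zero eventually lie in $A_3$. Hence $H_n\in\mathcal P$ for large $n$. Every root of $A_3$ is then irreducible, since no three centres are collinear. We may take $[\omega_3]=h_3$.

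These K3 surfaces converge without collapse to a singular orbifold [KT, An]. Rescaling at points of maximal curvature gives a nonflat hyperkähler ALE limit $Y''$ [BKN]. Its roots give (−2)-classes of $X$ with periods tending to zero, so they lie in $A_3$. The curvature scale is therefore comparable to $n^{-1/2}$.

At that scale the holomorphic spheres representing the roots of $A_3$ have bounded area, and hence bounded diameter. Their intersection numbers show that their union is connected and meets the core of the bubble. So $H_2(Y'')=A_3$, with the periods of $Y$ up to scale. Kronheimer's Torelli theorem [Kr] identifies $Y''$ with $Y$ up to scale. Thus Proposition 9 applies to $H_n$ for some large $n$.

Finally, consider those $H$ near $H_n$ for which the period map $A_3\otimes\mathbb R\to\mathbb R^3$ has determinant zero. This map has rank two at $H_n$, and its entries vary freely with a basis of $H$. So these $H$ form a smooth hypersurface. For each of them, a small rotation of the triple makes $\omega_3$ exact on $Y_{2R}$, and Proposition 9 applies. This proves Theorem B. ∎
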